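# Sharp sub-Gaussian bounds for the Liouville heat kernel for all γ ∈ (0,2)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(0,2)$ we prove matching upper and lower off-diagonal bounds for the heat kernel of Liouville Brownian motion. Let $D$ be the Liouville quantum gravity metric and $d$ its dimension. Almost surely, for small $t$ and locally uniformly in $x,y$, the quantity $-\log p_t(x,y)$ is comparable to $(D(x,y)^d/t)^{1/(d-1)}$ whenever the latter exceeds a constant times $\log(1/t)$. The constants are deterministic, and there is no logarithmic correction in the exponent.

## 1. Introduction

Fix $\gamma\in(0,2)$ and a mass $m>0$. We work in the setting of Andres and Kajino [AK]. Thus $X$ is the massive Gaussian free field (GFF) on $\mathbb R^2=\mathbb C$, and $M$ is its Liouville measure. The process $\mathcal B$ is Liouville Brownian motion [GRV, Be1], with quenched laws $P_x$ and heat kernel $p_t(x,y)$ with respect to $M$.

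Let $D$ be the $\gamma$-Liouville quantum gravity (LQG) metric of $X$ [DDDF, GM1], and let $d=d_\gamma>2$ be its dimension. Write
$$
\Phi=\Phi_t(x,y)=\Big(\frac{D(x,y)^d}{t}\Big)^{\frac1{d-1}},\qquad \ell=\log\frac1t .
$$

### Previous results

**The bound of Andres and Kajino** [AK, Theorem 1.2]. Almost surely, for each $\beta>\frac12(\gamma+2)^2$ and each bounded $U$, there are random $L_1,L_2>0$ such that
$$
p_t(x,y)\le L_1t^{-1}\ell\,\exp\Big(-L_2\Big(\frac{|x-y|^\beta\wedge1}{t}\Big)^{\frac1{\beta-1}}\Big),\qquad t\le\tfrac12,\ x\in\mathbb C,\ y\in U. \tag{1.1}
$$
They also proved that $p_t(x,x)=t^{-1+o(1)}$ for $M$-almost every $x$. Maillard, Rhodes, Vargas and Zeitouni [MRVZ] obtained non-matching upper and lower bounds on the torus.

**General $\gamma$.** Ding, Zeitouni and Zhang [DZZ] proved, for the zero-boundary field and a fixed pair $x\ne y$, that
$$p_t(x,y)=\exp\big(-t^{-1/(d-1)+o(1)}\big).$$
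See [DG1] for the exponent $d$. This estimate does not detect the dependence on $x$ and $y$. Ang, Falconet and Sun [AFS] showed that a $D$-ball of radius $s$ has volume $s^{d+o(1)}$, and that with high probability its exit time is $s^{d+o(1)}$. The more recent papers [BW, BK] concern on-diagonal and spectral asymptotics.

**The case $\gamma=\sqrt{8/3}$, where $d=4$.** The sharpest known bounds are due to Andres, Kajino, Kavvadias and Miller [AKKM]. On the LQG sphere they prove, for some finite $\kappa$ and with $D=D(x,y)$,
$$
\exp\big(-\Phi\,\log^\kappa(D/t)\big)\le p_t(x,y)\le L_1t^{-1}\ell^\kappa\exp\big(-L_2\Phi\,\log^{-\kappa}(e+D/t)\big). \tag{1.2}
$$
The lower bound holds when $t/D$ is small. Their proof uses the Markovian structure of the Brownian map, which, as they explain, is unavailable for other $\gamma$.

### New results

**Theorem 1.** Let $\gamma\in(0,2)$. There are deterministic constants $c,C\in(0,\infty)$ such that almost surely the following holds. For every bounded $U\subset\mathbb C$ there is $t_0>0$ such that, for all $x,y\in U$ and $t\in(0,t_0]$,
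$$
t^{C}\exp\Big(-C\Big(\frac{D(x,y)^d}{t}\Big)^{\frac1{d-1}}\Big)\ \le\ p_t(x,y)\ \le\ t^{-C}\exp\Big(-c\Big(\frac{D(x,y)^d}{t}\Big)^{\frac1{d-1}}\Big).
$$

In particular, $-\log p_t(x,y)$ is comparable to $\Phi$ whenever $\Phi\ge(2C/c)\ell$. Also, simultaneously for all $x,y$,
$$
c\,D(x,y)^{\frac d{d-1}}\le\liminf_{t\downarrow0}\big(-t^{\frac1{d-1}}\log p_t(x,y)\big)\le\limsup_{t\downarrow0}\big(-t^{\frac1{d-1}}\log p_t(x,y)\big)\le C\,D(x,y)^{\frac d{d-1}} .
$$
So the theorem covers every $\gamma$, and it has neither the $o(1)$ of [DZZ] nor the logarithms in the exponents of (1.2).

**Corollary 2.** Almost surely:

(a) The bound (1.1) holds with the exponent $\frac1{\beta-1}$ replaced by $\frac1{d-1}$, and with no larger exponent.

(b) $\log p_t(x,x)/\log(1/t)\to1$ as $t\downarrow0$, locally uniformly in $x$. Hence the spectral dimension is $2$ at every point.

For $\gamma=\sqrt{8/3}$, part (a) raises the exponent from less than $0.18$ to $1/3$.

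We do not prove that the lower and upper limits above coincide. In the near-diagonal window $\Phi\lesssim\ell$, Theorem 1 determines $p_t$ only up to a power of $t$, so it does not replace the logarithmic on-diagonal bounds of [AK, AKKM].

### Method

Call an annulus *good* if the time needed to cross it is controlled by the $d$-th powers of the distances around and across it. This property is unchanged when a constant is added to the field, so for the whole-plane GFF its probability is the same at every scale.

We show that every finite tree of $100$-adic squares contains a fixed proportion of squares whose surrounding annuli are disjoint. A Gaussian Hölder inequality and a Peierls argument then show that every large tree has a fixed proportion of disjoint good annuli. Both heat kernel bounds follow by attaching a suitable tree to a path. No logarithm is lost, because good annuli are counted over the whole tree instead of being sought near each point separately.

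Comparing quantities around and across annuli is an idea from [GM2, DG2]. Percolation arguments and chains of balls were applied to this heat kernel in [DZZ, AKKM]. The passage from exit times to heat kernel upper bounds is standard.

## 2. Known facts

We write $B(z,r)$ for Euclidean discs and $\tau_V$ for the exit time of $\mathcal B$ from an open set $V$. Put
$$\mathcal E(V)=\sup_zE_z[\tau_V].$$
The letters $L,L'$ denote random positive constants, which may depend on a bounded set $U$.

### 2.1 Liouville Brownian motion

Almost surely, $\mathcal B$ is a conservative diffusion from every starting point. It is the time change of a planar Brownian motion by the additive functional $F$ with Revuz measure $M$. The following hold for every bounded $U$.

**(L1)** [AK, Theorems 1.1 and 1.2]. The kernel $p_t(x,y)$ is symmetric, jointly continuous and strictly positive. Moreover $p_t(x,y)\le Lt^{-1}\ell$ for $x\in\mathbb C$, $y\in U$ and $t\le\frac12$.

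It follows that the Chapman–Kolmogorov equation holds pointwise. For $u<t\le\frac12$, the process $(p_{t-v}(\mathcal B_v,y))_{0\le v\le u}$ is therefore a bounded continuous martingale.

**(L2)** [AK, Lemmas 3.1 and 6.3]. We have $E_z[\tau_V]=\int g_V(z,w)M(dw)$, where $g_V$ is the Green function of Brownian motion. There is a deterministic $\alpha>0$ with $M(B(w,r))\le Lr^\alpha$ for $w\in U$ and $r\le1$.

Since $g_V(z,w)\le\frac1\pi\log(\operatorname{diam}V/|z-w|)$, summing over dyadic annuli shows that $\mathcal E(V)<\infty$ for bounded $V$, and that
$$
\mathcal E(B(w,r))\le L'r^\alpha,\qquad w\in U,\ r\le1. \tag{2.1}
$$

**(L3)** [AK, Proposition 3.3]. For each $r>0$, $\sup_{w\in U}P_w[\tau_{B(w,r)}\le t]\to0$ as $t\downarrow0$.

### 2.2 The LQG metric and measure

Let $\xi=\gamma/d$ and $Q=2/\gamma+\gamma/2$. If $h$ is a whole-plane GFF plus a continuous function, it has an LQG metric $D_h$ [GM1] and an LQG measure $M_h$ [DS]. Almost surely, $D_h$ is a length metric inducing the Euclidean topology, and the following hold.

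* **Locality.** For deterministic open $V$, the restriction $h|_V$ determines $M_h|_V$ and the $D_h$-lengths of paths in $V$.
* **Weyl scaling.** Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$ and the measure by $e^{\gamma f}$.
* **Coordinate change.** For fixed $r>0$ and $z$, the map $w\mapsto rw+z$ carries the metric and measure of $h(r\,\cdot+z)+Q\log r$ to those of $h$.

The field $X$ belongs to this class. To see this, let $Y$ be an independent centred Gaussian field with $Y(0)=0$ and
$$
\mathbb E(Y(z)-Y(w))^2=\frac1{2\pi}\int_{\mathbb R^2}|e^{ik\cdot z}-e^{ik\cdot w}|^2\Big(\frac1{|k|^2}-\frac1{|k|^2+m^2}\Big)dk .
$$
The right side is $O(|z-w|)$, so $Y$ has a continuous version. Adding spectral densities shows that $X+Y$ is a whole-plane GFF modulo constants. From now on we write
$$X=h+f,$$
where $h$ is a whole-plane GFF with average zero on the unit circle and $f$ is continuous. Modulo additive constants, the law of $h$ is invariant under translations and dilations.

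By uniqueness of Gaussian multiplicative chaos [Sh, Be2], $M$ is a deterministic multiple of $M_X$. We normalise the LQG measure so that $M=M_X$, and we put $D=D_X$.

By Weyl scaling, $(D,M)$ and $(D_h,M_h)$ are comparable on bounded sets. So the following results for $h$ also hold for $X$.

**(M1)** [DFGPS, Theorem 1.7]. Let $0<\chi<\xi(Q-2)$ and $\beta>\gamma(Q+2)=\frac12(\gamma+2)^2$. Then
$$L^{-1}|x-y|^{\beta/d}\le D(x,y)\le L|x-y|^\chi,\qquad x,y\in U.$$

**(M2)** [AFS, Theorem 1.1]. For each $\epsilon>0$, we have $M(\{z:D(x,z)<\rho\})\le L\rho^{d-\epsilon}$ for all $x\in U$ and all small $\rho$. This is used only for Corollary 2(b).

We also need Liouville Brownian motion for $h$. Its clock is obtained by integrating $e^{-\gamma f}$ along the Brownian path against $dF$. For bounded $V$, Kac's moment formula gives
$$
E_w[(\tau^h_V)^k]=k!\,(G^k1)(w),\qquad G\varphi(w)=\int g_V(w,z)\varphi(z)M_h(dz). \tag{2.2}
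$$
These moments are continuous in $w\in V$ and at most $k!\,L^k$, so they determine the law of $\tau_V^h$. That law is thus a measurable function of $M_h|_V$. It respects coordinate changes because $g_V$ does.

### 2.3 A Gaussian Hölder inequality

**(G)** (Chen, Dafnis and Paouris [CDP, Theorem 1(i)].) Let $Z_1,\dots,Z_n$ be centred, jointly Gaussian random vectors. Suppose that their joint covariance matrix is at most $p$ times its block-diagonal part, as a quadratic form. Then, for nonnegative measurable $\varphi_j$,
$$\mathbb E\prod_j\varphi_j(Z_j)\le\prod_j\big(\mathbb E\,\varphi_j(Z_j)^p\big)^{1/p}.$$

## 3. Trees contain many disjoint annuli

For a square $S$ with centre $z_S$ and side $r_S$, define
$$
\begin{aligned}
A_S&=\{2r_S<|z-z_S|<8r_S\},&V_S&=\{3r_S<|z-z_S|<7r_S\},\\
W_S&=\{4r_S<|z-z_S|<6r_S\},&\Gamma_S&=\{|z-z_S|=5r_S\}.
\end{aligned}
$$
Say that $S$ is *near* $x$ if $|x-z_S|\le8r_S$. In a grid of congruent squares, fewer than $300$ are near a given point. If $S$ is not near $x$, then every path from $x$ to $S$ crosses $W_S$.

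Fix $R\in\mathbb N$ and call $[-R,R)^2$ the *root*. Subdivide it repeatedly, each square having
$$b=10^4$$
congruent half-open children. Squares of generation $k$ have side $r_k=2R\cdot100^{-k}$.

A *tree* is a finite nonempty set of these squares that is closed under taking parents. Breadth-first search encodes a tree of size $n$ by $bn$ bits, of which $n-1$ are ones. Hence
$$
\#\{\text{trees of size }n\}\le\binom{bn}{n-1}\le(eb)^n. \tag{3.1}
$$

**Lemma 3.** Every tree $T$ has a subset $\mathcal A(T)$ with $|\mathcal A(T)|\ge|T|/(2b)$ such that the annuli $A_S$, $S\in\mathcal A(T)$, are pairwise disjoint.

*Proof.* Let $T_k$ be the set of squares of generation $k$ in $T$. Call $S\in T_k$ *clear* if no $S'\in T_{k+1}$ satisfies
$$\tfrac32r_k\le|z_{S'}-z_S|\le9r_k.$$
If $S^*\in T$ has generation greater than $k$, then $S^*\subset S'$ for some $S'\in T_{k+1}$, and $A_{S^*}\subset B(z_{S'},r_k/10)$. So the annulus of a clear square is disjoint from the annuli of all squares of $T$ in later generations.

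Choose a largest subset of $T_k$ whose centres are at mutual distance at least $50r_k$, and let $N_k$ be its size. By maximality, $|T_k|\le99^2N_k\le bN_k$. We claim that each chosen square $S$ satisfies one of the following.

1. Some clear square of $T_k$ has its centre within $10r_k$ of $z_S$.
2. Two squares of $T_{k+1}$ have centres within $19r_k$ of $z_S$ and at distance at least $r_k/2=50r_{k+1}$ from each other.

Suppose that 1 fails. Then $S$ is not clear, so some $S'\in T_{k+1}$ has $|z_{S'}-z_S|\le9r_k$. Its parent $\hat S$ has $|z_{\hat S}-z_S|\le10r_k$, so $\hat S$ is not clear either. Hence some $S''\in T_{k+1}$ has $\frac32r_k\le|z_{S''}-z_{\hat S}|\le9r_k$. Since $|z_{S'}-z_{\hat S}|\le r_k$, the pair $S',S''$ satisfies 2.

Let $\Theta_k$ be the number of chosen squares satisfying 1. For each of them, put one corresponding clear square into $\mathcal A(T)$. The squares selected in generation $k$ have centres at least $30r_k$ apart, so their annuli are disjoint. Annuli from different generations are disjoint because the squares are clear.

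The pairs supplied by 2 for the remaining chosen squares together form a $50r_{k+1}$-separated set. Therefore
$$N_{k+1}\ge2(N_k-\Theta_k).$$
Summing over $k\ge0$ gives $\sum_k\Theta_k\ge\frac12\sum_kN_k\ge|T|/(2b)$. ∎

We fix a deterministic choice of $\mathcal A(T)$ for each tree $T$.

## 4. Good annuli

### 4.1 Decoupling

**Lemma 4.** There is $p\in[1,\infty)$ with the following property. Let $S_1,\dots,S_n$ be squares whose annuli $A_{S_j}$ are pairwise disjoint, and let $H_1,\dots,H_n$ be events. Assume one of the following.

(i) Each $H_j$ is determined by $h|_{V_{S_j}}$ modulo additive constants.

(ii) All the squares have side $1$, and each $H_j$ is determined by $X|_{V_{S_j}}$.

Then $\mathbb P[\bigcap_jH_j]\le\prod_j\mathbb P[H_j]^{1/p}$.

*Proof.* Consider (i). Put $\|u\|_A^2=\frac1{2\pi}\int_A|\nabla u|^2$ and $\|u\|=\|u\|_{\mathbb C}$. For a test function $g$ with integral zero, the standard deviation of $(h,g)$ is
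$$\operatorname{sd}(g)=\sup\Big\{\int gu:\ u\in C_c^\infty(\mathbb C),\ \|u\|\le1\Big\}.$$

Let $\psi_j\in C_c^\infty(A_{S_j})$ be equal to $1$ on $V_{S_j}$. Take the $\psi_j$ to be translates and dilates of one function. Let $\bar u_j$ be the mean of $u$ on $A_{S_j}$. The Poincaré inequality on an annulus and scale invariance give a universal $p\ge1$ with
$$\|\psi_j(u-\bar u_j)\|^2\le p\,\|u\|_{A_{S_j}}^2.$$

Now let $g_j\in C_c^\infty(V_{S_j})$ have integral zero. Since the annuli are disjoint,
$$
\sum_j\int g_ju=\sum_j\int g_j\psi_j(u-\bar u_j)\le\sqrt p\sum_j\operatorname{sd}(g_j)\|u\|_{A_{S_j}}\le\sqrt p\Big(\sum_j\operatorname{sd}(g_j)^2\Big)^{1/2}\|u\|.
$$
Thus $\operatorname{Var}(h,\sum_jg_j)\le p\sum_j\operatorname{Var}(h,g_j)$.

This is the hypothesis of (G) when $Z_j$ is any finite vector of pairings of $h$ with such test functions in $V_{S_j}$. Apply (G) to $\varphi_j(Z_j)=\mathbb P[H_j\mid Z_j]$, noting that $\mathbb E\,\varphi_j(Z_j)^p\le\mathbb P[H_j]$. Let the test functions exhaust a countable dense set. Martingale convergence gives the claim.

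For (ii), use the norm $\|u\|_A^2=\frac1{2\pi}\int_A(|\nabla u|^2+m^2u^2)$, allow arbitrary test functions, and take $\bar u_j=0$. At unit scale, the bound $\|\psi_ju\|^2\le p\|u\|^2_{A_{S_j}}$ holds with $p=p(m)$. The rest is unchanged. ∎

Let $\operatorname{ar}(S)$ be the infimum of the $D$-lengths of loops in $W_S$ that separate its two boundary circles. Let $\operatorname{ac}(S)$ be the $D$-distance between these circles. These are the distances *around* and *across* $W_S$. Both lie in $(0,\infty)$, because $D$ is a length metric inducing the Euclidean topology. Both are determined by lengths of paths in $\overline{W_S}\subset V_S$.

**Lemma 5.** Almost surely, every $D$-bounded set is bounded in the Euclidean metric.

*Proof.* A path from $0$ to $\partial B(0,\rho)$ meets every square of some self-avoiding chain of $n\ge\rho/2$ closed unit lattice squares. The chain starts at $[0,1]^2$, and consecutive squares touch. There are at most $8^n$ such chains of length $n$.

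If $n\ge600$, at least $n/2$ squares of the chain are not near $0$. Among these we can fix at least $n/512$ whose centres are congruent modulo $16\mathbb Z^2$. Their annuli are disjoint.

By stationarity, $q=\mathbb P[\operatorname{ac}(S)<a]$ is the same for all unit squares, and $q\to0$ as $a\downarrow0$. By Lemma 4(ii), the probability that, in some chain of length $n$, at least half of the fixed squares have $\operatorname{ac}<a$ is at most
$$8^n\,2^n\,q^{n/(1024p)}.$$
This is summable in $n$ if $a$ is small. By Borel–Cantelli, $D(0,\partial B(0,\rho))\ge a\rho/2048$ for all large $\rho$. ∎

### 4.2 Every large tree has many good annuli

Put $\nu=1/(5b)$, and define $\varepsilon\in(0,1)$ by
$$
eb\,\varepsilon^{\nu/2}=e^{-1}. \tag{4.1}
$$
For $K\ge1$, call a square $S$ *$K$-good* if
$$
\sup_{w\in\Gamma_S}E_w\Big[\exp\Big(-\frac{K\tau_{W_S}}{\operatorname{ar}(S)^d}\Big)\Big]\le\varepsilon \tag{4.2}
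$$
and
$$
\mathcal E(W_S)\le K\operatorname{ac}(S)^d. \tag{4.3}
$$

**Proposition 6.** There is a deterministic $K$ such that almost surely the following holds. For each $R\in\mathbb N$ there is $n_0<\infty$ such that, for every tree $T$ with $|T|\ge n_0$, the family $\mathcal A(T)$ contains at least $\nu|T|$ squares that are $K$-good.

*Proof.* Define *$K$-good for $h$* in the same way, using $D_h$ and $\tau^h$.

Adding a constant $a$ to the field multiplies exit times by $e^{\gamma a}$. It multiplies $\operatorname{ar}^d$ and $\operatorname{ac}^d$ by $e^{\xi da}=e^{\gamma a}$ as well. So goodness is unchanged. By locality and (2.2), the event that $S$ is $K$-good for $h$ is determined by $h|_{V_S}$ modulo constants.

By the coordinate change rule and the invariance of the law of $h$, the probability $q(K)$ that this event fails is the same for all squares. By (L2), (L3) and the local boundedness of $f$, a given square is almost surely $K$-good for $h$ once $K$ is large enough. Hence $q(K)\to0$ as $K\to\infty$.

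Choose $K'\ge1$ with $2eb\,q(K')^{1/(4bp)}\le\frac12$. Consider the event that, for some tree $T$ of size $n$, at least half of the squares of $\mathcal A(T)$ fail to be $K'$-good for $h$. By (3.1), Lemma 3 and Lemma 4(i), its probability is at most
$$(eb)^n\,2^n\,q(K')^{n/(4bp)}\le2^{-n}.$$
By Borel–Cantelli, for every sufficiently large tree $T$, the family $\mathcal A(T)$ contains at least $|T|/(4b)$ squares that are $K'$-good for $h$.

Suppose that the oscillation of $f$ on $A_S$ is at most $(\log2)/\gamma$. Then passing from $h$ to $X$ changes the ratios $\tau_{W_S}/\operatorname{ar}(S)^d$ and $\tau_{W_S}/\operatorname{ac}(S)^d$ by a factor of at most $2$, for each Brownian path. By uniform continuity, this oscillation bound holds for all but finitely many squares in the subdivision of the root. Since $\nu<1/(4b)$, the proposition follows with $K=2K'$. ∎

### 4.3 Conventions

From now on, *good* means $K$-good with this $K$. We fix an environment in which all the almost sure statements above hold.

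The phrase *for small $t$* means for $t\le t_0$. Here $t_0$ may depend on the environment and on the bounded sets involved, but not on the points chosen in them.

Fix $\chi$ as in (M1), and put
$$a_0=\max(2/\chi,\,6/\alpha),\qquad k_*=\lceil a_0\ell\rceil .$$
Then $r_{k_*}\le2Rt^{a_0}$. By (M1) and (2.1), for small $t$,
$$
\text{every square of generation $k_*$ has $D$-diameter less than }t, \tag{4.4}
$$
$$
\mathcal E(B(w,r_{k_*}))\le t^5\quad\text{for all }w\in[-R-1,R+1]^2. \tag{4.5}
$$

## 5. The upper bound

Let $\sigma(x,\rho)$ be the exit time of $\mathcal B$ from the metric ball $\{z:D(x,z)<\rho\}$.

**Proposition 7.** There are deterministic $c_1,C_1>0$ with the following property. Let $U$ be bounded and let $\rho_0<\infty$. For small $t$, all $x\in U$, and all $\rho\le\rho_0$ such that $\Psi:=(\rho^d/t)^{1/(d-1)}\ge C_1\ell$,
$$P_x[\sigma(x,\rho)\le t]\le2e^{-c_1\Psi}.$$

*Proof.* By Lemma 5, we can choose a root containing all points within $D$-distance $\rho_0$ of $U$. Put
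$$\theta=(2Kb)^{-1/(d-1)},\qquad n=\lfloor\theta\Psi\rfloor,\qquad s=\rho/n,\qquad\lambda=K/s^d.$$
Then
$$
\lambda t=\frac{Kn^d}{\Psi^{d-1}}\le\frac n{2b}. \tag{5.1}
$$
Since $d>2$, we have $\Psi\le1/t$ for small $t$. Hence $s^d\ge t/\Psi\ge t^2$, and so $s\ge t$. Choose the deterministic constant $C_1$ so large that, for small $t$,
$$
n\ge\theta\Psi/2,\qquad n/b\ge n_0,\qquad\nu n/b\ge1200k_*. \tag{5.2}
$$

**Step 1: a fixed tree.** For a tree $T$, let
$$\mathcal H(T)=\{S\in\mathcal A(T):\ S\text{ is good, }S\text{ is not near }x,\ \operatorname{ar}(S)\ge s\}.$$
This set does not depend on the trajectory of $\mathcal B$. Let $\zeta_T$ be the first time by which, for every $S\in\mathcal H(T)$, the process has hit $\Gamma_S$ and afterwards left $W_S$.

For $S\in\mathcal H(T)$ and $w\in\Gamma_S$, (4.2) gives $E_w[e^{-\lambda\tau_{W_S}}]\le\varepsilon$. The annuli are disjoint, so between hitting $\Gamma_S$ and leaving $W_S$ the process hits no other circle of the family. Apply the strong Markov property each time a new circle is hit. This gives
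$$
E_x[e^{-\lambda\zeta_T}]\le\varepsilon^{|\mathcal H(T)|}. \tag{5.3}
$$

**Step 2: the tree of a trajectory.** Write $\sigma=\sigma(x,\rho)$, which is finite almost surely. We claim that for every trajectory there is a tree $T$ with
$$
|T|\ge n/b,\qquad|\mathcal H(T)|\ge\nu|T|/2,\qquad\zeta_T\le\sigma. \tag{5.4}
$$

For $0\le i\le n$, let $t_i$ be the *last* time in $[0,\sigma]$ at which $D(x,\mathcal B)=is$, and put $z_i=\mathcal B_{t_i}$. These points are at mutual $D$-distance at least $s$.

Let $T$ be the set of squares containing at least two of the points $z_i$. By (4.4), $T$ is a tree all of whose generations are less than $k_*$. For each $i$, the largest square containing $z_i$ and no other $z_j$ is a child of a square of $T$. Hence $b|T|\ge n$.

Suppose that $S\in T$ is near neither $x$ nor $z_n$. Let $z_i,z_j\in S$ with $i<j$, and let $\mathcal L$ be a loop in $W_S$ separating its boundary circles.

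* Every path from $x$ to $z_i$ meets $\mathcal L$. Since $D$ is a length metric, $\min_{\mathcal L}D(x,\cdot)\le is$.
* The path $\mathcal B|_{[t_j,\sigma]}$ goes from $z_j$ to $z_n$, so it meets $\mathcal L$. It stays in $\{D(x,\cdot)\ge js\}$, so $\max_{\mathcal L}D(x,\cdot)\ge js$.

Thus $\mathcal L$ has length at least $s$, and $\operatorname{ar}(S)\ge s$.

At most $600k_*$ squares of $T$ are near $x$ or $z_n$. Proposition 6 and (5.2) therefore give
$$|\mathcal H(T)|\ge\nu|T|-600k_*\ge\nu|T|/2.$$
Finally, for each $S\in\mathcal H(T)$, the trajectory travels from $x$ to $S$ by time $\sigma$, and so crosses $W_S$. Hence $\zeta_T\le\sigma$. This proves (5.4).

**Step 3: summing over trees.** By (5.4), $e^{-\lambda\sigma}$ is at most the sum of $e^{-\lambda\zeta_T}$ over all trees satisfying the first two conditions there. By (3.1), (5.3) and (4.1),
$$E_x[e^{-\lambda\sigma}]\le\sum_{j\ge n/b}(eb)^j\varepsilon^{\nu j/2}\le2e^{-n/b}.$$
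Markov's inequality and (5.1) give $P_x[\sigma\le t]\le2e^{-n/(2b)}$. Take $c_1=\theta/(4b)$. ∎

**Proof of the upper bound in Theorem 1.** Let $x,y\in U$ and $\rho=D(x,y)/2$. Every point is at $D$-distance at least $\rho$ from $x$ or from $y$. By symmetry and (L1), for small $t$,
$$
p_t(x,y)=\int p_{t/2}(x,z)p_{t/2}(z,y)M(dz)\le t^{-2}\Big(P_x[\sigma(x,\rho)\le\tfrac t2]+P_y[\sigma(y,\rho)\le\tfrac t2]\Big).
$$
We have $(\rho^d/(t/2))^{1/(d-1)}=\Phi/2$. If $\Phi\ge4C_1\ell$, then Proposition 7 at time $t/2$ gives
$$p_t(x,y)\le4t^{-2}e^{-c_1\Phi/2}.$$
If $\Phi<4C_1\ell$, then (L1) gives
$$p_t(x,y)\le t^{-2}\le t^{-2-2c_1C_1}e^{-c_1\Phi/2}.$$
Together these prove the upper bound. ∎

## 6. The lower bound

Fix a bounded set $U$. By Lemma 5, we can choose a root containing all points within $D$-distance $2\operatorname{diam}_DU$ of $U$. Let $\varsigma_y$ be the hitting time of $\overline B(y,r_{k_*}/4)$ by $\mathcal B$.

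**Proposition 8.** There is a deterministic $C_2$ such that, for small $t$ and all $x,y\in U$,
$$P_x[\varsigma_y\le t/2]\ge e^{-C_2(\Phi+\ell)}.$$

*Proof.* Put
$$N=\Phi+\ell,\qquad s=\eta\,(t/N)^{1/d},$$
where the deterministic constant $\eta\in(0,1)$ is chosen at the end. Then
$$
D(x,y)/s=\eta^{-1}\Phi^{(d-1)/d}N^{1/d}\le N/\eta. \tag{6.1}
$$
Call a disc $V$ *fast* if $\mathcal E(V)\le Ks^d$. A disc contained in a fast disc is fast. For small $t$ we have $N\le1/t$, and hence $Ks^d\ge t^5$. So all the discs in (4.5) are fast.

**Step 1: covering a short path.** Let $\Pi$ be a path from $x$ to $y$ of $D$-length at most $2D(x,y)$. It lies in the root. Call a square $S$ *terminal* if either

* $S$ has generation $k_*$, or
* $S$ is good, $S$ is near neither $x$ nor $y$, and $\operatorname{ac}(S)\le s$.

Let $T$ be the set of squares that meet $\Pi$, are not terminal, and have no terminal ancestor. The root is near $x$, so it belongs to $T$. Thus $T$ is a tree all of whose generations are less than $k_*$.

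If $S\in\mathcal A(T)$ is good and near neither $x$ nor $y$, then $\operatorname{ac}(S)>s$ and $\Pi$ crosses $W_S$. The annuli are disjoint, so there are at most $2D(x,y)/s$ such squares. Proposition 6 and (6.1) give
$$
|T|\le n_0+\nu^{-1}\big(2N/\eta+600k_*\big). \tag{6.2}
$$

Let $\mathcal F$ be the set of terminal squares that meet $\Pi$ and whose parent is in $T$. These squares cover $\Pi$. The set $T^+=T\cup\mathcal F$ is a tree, and $|T^+|\le(1+b)|T|$. Moreover,
$$
B(w,r_S)\text{ is fast for all }S\in\mathcal F\text{ and }w\in\Gamma_S. \tag{6.3}
$$
For squares of generation $k_*$ this follows from (4.5). For the others it follows from (4.3), since $B(w,r_S)\subset W_S$.

**Step 2: a chain of circles.** The open discs $B(z_S,5r_S)$, $S\in\mathcal F$, cover $\Pi$. Keep only those that are maximal under inclusion. They still cover $\Pi$, and if two of them intersect, then their boundary circles intersect.

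Since $\Pi$ is connected, there are $S_1,\dots,S_I\in\mathcal F$ such that
$$x\in B(z_{S_1},5r_{S_1}),\qquad y\in B(z_{S_I},5r_{S_I}),\qquad\Gamma_{S_i}\cap\Gamma_{S_{i+1}}\ne\emptyset\quad(i<I).$$
The squares $S_1$ and $S_I$ are terminal, and they are near $x$ and $y$ respectively. So both have generation $k_*$.

**Step 3: a short chain of fast discs.** A *node* is a pair $(w,k)$ such that $B(w,r_k)$ is fast and $w$ is within $6r_k$ of the centre of some square of generation $k$ in $T^+$. A *step* from a node $(w,k)$ to a node $(w',k')$ is allowed if
$$|w-w'|\le r_k/2\qquad\text{and}\qquad k'\le k+1.$$

There is a finite chain of steps from $(x,k_*)$ to $(y,k_*)$, built from three kinds of moves.

* Every point of the closed discs bounded by $\Gamma_{S_1}$ and $\Gamma_{S_I}$ gives a node of generation $k_*$, by (4.5). So we can move from $x$ to $\Gamma_{S_1}$, and from $\Gamma_{S_I}$ to $y$.
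* By (6.3), we can move along each circle $\Gamma_{S_i}$ at the generation of $S_i$.
* Let $w\in\Gamma_S\cap\Gamma_{S'}$, where $S,S'\in\mathcal F$ have generations $k\le k'$. For $k\le j\le k'$, the disc $B(w,r_j)\subset B(w,r_k)$ is fast. The square of generation $j$ containing $S'$ lies in $T^+$, and its centre is within $5r_{k'}+r_j\le6r_j$ of $w$. So each $(w,j)$ is a node, and we can pass between the two circles in either direction.

Take a chain with the smallest number $J$ of nodes. If two of its nodes have the same generation $k$ and are not consecutive, then their centres are more than $r_k/2$ apart. Otherwise the chain could be shortened.

A disc of radius $6r_k$ contains at most $625$ points that are $r_k/2$-separated. Treating even and odd positions in the chain separately, we get $J\le1250|T^+|$. For small $t$ we have $n_0\le\ell$ and $k_*\le2a_0\ell$. So (6.2) gives
$$
J\le C_3N/\eta, \tag{6.4}
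$$
where $C_3$ is deterministic and does not depend on $\eta$.

**Step 4: following the chain.** Consider a step from $(w,k)$ to $(w',k')$, and start the process at any point of $\overline B(w,r_k/4)$. The target $\overline B(w',r_{k'}/4)$ contains $\overline B(w',r_k/400)$. The process is a time change of Brownian motion. By scaling, it hits the target before leaving $B(w,r_k)$ with probability at least $2\delta$, for a universal $\delta>0$.

Since $B(w,r_k)$ is fast, its exit time exceeds $Ks^d/\delta$ with probability at most $\delta$. So the target is reached within time $Ks^d/\delta$ with probability at least $\delta$. The strong Markov property gives
$$P_x[\varsigma_y\le JKs^d/\delta]\ge\delta^J.$$
By (6.4), $JKs^d/\delta\le C_3K\eta^{d-1}t/\delta$. Choose $\eta$ so that this is at most $t/2$. The proposition follows with $C_2=C_3\eta^{-1}\log(1/\delta)$. ∎

It remains to turn this hitting estimate into a bound at the exact time $t$.

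**Lemma 9.** For small $t$, we have $p_u(z,y)\ge t$ whenever $y\in U$, $|z-y|\le r_{k_*}/4$ and $u\in[t/2,t]$.

*Proof.* Let $V=B(y,r_{k_*})$ and $\tau=\tau_V$. By (L1), for small $t$,
$$p_v(w,w')\le t^{-2},\qquad w,w'\in\overline V,\quad v\in[t/8,t].$$
Let $(\mathsf P_v)$ be the semigroup on $L^2(M)$. For $v\ge t/4$,
$$p_v(w,y)=\big\langle\mathsf P_{v-t/8}\,p_{t/16}(w,\cdot),\ p_{t/16}(y,\cdot)\big\rangle .$$
Here $\|p_{t/16}(w,\cdot)\|_2^2=p_{t/8}(w,w)$. The spectral theorem gives $\|\mathsf P_a-\mathsf P_{a'}\|\le3|a-a'|/t$ for $a,a'\ge t/8$. Therefore
$$
|p_v(w,y)-p_{v'}(w,y)|\le3t^{-3}|v-v'|,\qquad w\in\overline V,\quad v,v'\in[t/4,t]. \tag{6.5}
$$

Define $H(w)=E_w[p_u(\mathcal B_\tau,y)]$ for $w\in V$. The point $\mathcal B_\tau$ has the Brownian exit distribution, so $H$ is a nonnegative harmonic function. With $\tau'=\tau\wedge(t/4)$, optional stopping gives
$$p_u(w,y)=E_w[p_{u-\tau'}(\mathcal B_{\tau'},y)].$$
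By (6.5) and (4.5),
$$|p_u(w,y)-H(w)|\le3t^{-3}E_w[\tau]+t^{-2}P_w[\tau>t/4]\le7t^2 .$$

Harnack's inequality gives $H(z)\ge\frac35H(y)$. Also, $p_u(y,y)$ is nonincreasing in $u$. Hence
$$p_u(z,y)\ge\tfrac35\,p_1(y,y)-12t^2.$$
By (L1), $\inf_{y\in U}p_1(y,y)>0$. So the right side exceeds $t$ for small $t$. ∎

**Proof of the lower bound in Theorem 1.** Stop the martingale $p_{t-v}(\mathcal B_v,y)$ at time $\varsigma_y\wedge(t/2)$. Lemma 9 and Proposition 8 give
$$p_t(x,y)\ge t\,P_x[\varsigma_y\le t/2]\ge t^{1+C_2}e^{-C_2\Phi}.$$
This completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 2

**(a)** Put
$$\Lambda=\Big(\frac{|x-y|^\beta\wedge1}t\Big)^{1/(d-1)}.$$
If $\Lambda\le1$, or if $t$ is bounded away from $0$, the asserted bound follows from (L1) after increasing $L_1$. So assume that $t$ is small and $\Lambda>1$. Then $|x-y|>t^{1/\beta}$.

First let $x,y$ lie in the Euclidean $2$-neighbourhood of $U$. Choose $\beta'$ with $\frac12(\gamma+2)^2<\beta'<\beta$. By (M1),
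$$\Phi^{d-1}\ge L^{-1}|x-y|^{\beta'}/t\ge L^{-1}\max\big(\Lambda^{d-1},\,t^{\beta'/\beta-1}\big).$$
Thus $\Phi/\ell\to\infty$ uniformly over these pairs. For small $t$, Theorem 1 gives
$$
p_t(x,y)\le e^{-c\Phi/2}\le e^{-L'\Lambda}. \tag{7.1}
$$

Now let $y\in U$ and $|x-y|>1$. By (7.1), for small $t$ and some $L_2>0$,
$$p_u(w,y')\le\exp(-L_2t^{-1/(d-1)})\qquad\text{if }u\le t,\quad|w-y|=1,\quad|y'-y|<\tfrac12.$$
Apply the strong Markov property at the hitting time of $\partial B(y,1)$. It gives the same bound for $p_t(x,y')$ for $M$-almost every $y'\in B(y,\frac12)$. By continuity and the full support of $M$, the bound also holds at $y'=y$.

This proves (1.1) with exponent $1/(d-1)$. A larger exponent would contradict the lower bound of Theorem 1 for any fixed $x\ne y$.

**(b)** Apply Proposition 7 with $\rho=t^{1/d}(C_1\ell)^{(d-1)/d}$. For small $t$, it gives $P_x[D(x,\mathcal B_t)<\rho]\ge\frac12$ for all $x\in U$. By the Cauchy–Schwarz inequality and (M2),
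$$p_{2t}(x,x)=\int p_t(x,z)^2M(dz)\ge\frac1{4M(\{z:D(x,z)<\rho\})}\ge\frac{\rho^{-d+\epsilon}}{4L}.$$
Since $\epsilon>0$ is arbitrary, $\inf_{x\in U}p_t(x,x)\ge t^{-1+o(1)}$. The matching upper bound is (L1). ∎

## References

[AK] S. Andres, N. Kajino, *Continuity and estimates of the Liouville heat kernel with applications to spectral dimensions*, Probab. Theory Related Fields 166 (2016), 713–752.

[AKKM] S. Andres, N. Kajino, K. Kavvadias, J. Miller, *Two-sided heat kernel bounds for $\sqrt{8/3}$-Liouville Brownian motion*, arXiv:2507.13269.

[AFS] M. Ang, H. Falconet, X. Sun, *Volume of metric balls in Liouville quantum gravity*, Electron. J. Probab. 25 (2020).

[Be1] N. Berestycki, *Diffusion in planar Liouville quantum gravity*, Ann. Inst. H. Poincaré Probab. Stat. 51 (2015).

[Be2] N. Berestycki, *An elementary approach to Gaussian multiplicative chaos*, Electron. Commun. Probab. 22 (2017).

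[BK] N. Berestycki, J. Klein, *Spectral expansion of LQG heat trace and KPZ scaling*, arXiv:2606.26958.

[BW] N. Berestycki, M. D. Wong, *Weyl's law in Liouville quantum gravity*, arXiv:2307.05407.

[CDP] W.-K. Chen, N. Dafnis, G. Paouris, *Improved Hölder and reverse Hölder inequalities for Gaussian random vectors*, Adv. Math. 280 (2015).

[DDDF] J. Ding, J. Dubédat, A. Dunlap, H. Falconet, *Tightness of Liouville first passage percolation for $\gamma\in(0,2)$*, Publ. Math. IHÉS 132 (2020).

[DG1] J. Ding, E. Gwynne, *The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds*, Comm. Math. Phys. 374 (2020).

[DG2] J. Ding, E. Gwynne, *Up-to-constants comparison of Liouville first passage percolation and Liouville quantum gravity*, Sci. China Math. 66 (2023).

[DZZ] J. Ding, O. Zeitouni, F. Zhang, *Heat kernel for Liouville Brownian motion and Liouville graph distance*, Comm. Math. Phys. 371 (2019).

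[DFGPS] J. Dubédat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, *Weak LQG metrics and Liouville first passage percolation*, Probab. Theory Related Fields 178 (2020).

[DS] B. Duplantier, S. Sheffield, *Liouville quantum gravity and KPZ*, Invent. Math. 185 (2011).

[GRV] C. Garban, R. Rhodes, V. Vargas, *Liouville Brownian motion*, Ann. Probab. 44 (2016).

[GM1] E. Gwynne, J. Miller, *Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$*, Invent. Math. 223 (2021).

[GM2] E. Gwynne, J. Miller, *Local metrics of the Gaussian free field*, Ann. Inst. Fourier 70 (2020).

[MRVZ] P. Maillard, R. Rhodes, V. Vargas, O. Zeitouni, *Liouville heat kernel: regularity and bounds*, Ann. Inst. H. Poincaré Probab. Stat. 52 (2016).

[Sh] A. Shamov, *On Gaussian multiplicative chaos*, J. Funct. Anal. 270 (2016).
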